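\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\ind}{Ind}
\DeclareMathOperator{\nul}{Nul}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\newcommand{\Sp}{\mathbb{S}^2}

\begin{document}
\title[Laplace eigenvalues on the sphere: a short proof]{A short proof of the isoperimetric inequality for Laplace eigenvalues on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Karpukhin, Nadirashvili, Penskoi and Polterovich that the $k$-th nonzero Laplace eigenvalue of a two-dimensional sphere of unit area is at most $8\pi k$. The proof covers metrics with conical singularities, the case of equality for $k=1$, the strict inequality for $k\geqslant2$, and sharpness. It needs neither the existence of maximal metrics nor the algebraic geometry of minimal spheres. We show by induction on the index that the integral of the potential of a Schr\"odinger operator is at most $8\pi$ times the index. The induction step combines two explicit deformations of the potential. One creates a second zero mode. The other is the double Moutard transformation, recently applied by Chen, Long and Zhang to multiplicities of eigenvalues.
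\end{abstract}
\maketitle

\section{Introduction and main results}

Let $g$ be a Riemannian metric on the sphere $\Sp$, and let
$$
0=\lambda_0(\Sp,g)<\lambda_1(\Sp,g)\leqslant\lambda_2(\Sp,g)\leqslant\dots
$$
be the eigenvalues of its non-negative Laplacian, listed with multiplicities. We study the scale-invariant quantities
$$
\bar\lambda_k(\Sp,g)=\lambda_k(\Sp,g)\Area(\Sp,g).
$$
The metric may have finitely many conical singularities. Near such a point it has the form $e^{2w}|z|^{2\beta}|dz|^2$ with $\beta>-1$ and $w$ bounded, and the eigenvalues are defined, as usual, by the min-max principle. A metric is called {\it round} if it is smooth and has constant curvature.

Our purpose is to give an elementary proof of the following result.

\begin{Theorem}[Karpukhin, Nadirashvili, Penskoi, Polterovich \cite{KNPP}]\label{main}
For every metric $g$ on $\Sp$ with at most finitely many conical singularities and every $k\geqslant1$,
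\begin{equation}\label{isop}
\bar\lambda_k(\Sp,g)\leqslant8\pi k.
\end{equation}
Equality holds if and only if $k=1$ and $g$ is round. For each $k\geqslant2$ there are smooth metrics, degenerating to a chain of $k$ touching round spheres of equal radii, along which $\bar\lambda_k$ tends to $8\pi k$.
\end{Theorem}

We deduce it from a statement which is better suited to induction. From now on $\Delta\geqslant0$, $\nabla$ and the area form $d\sigma$ refer to the standard metric $g_0$ on the unit sphere, and integrals are taken over $\Sp$ against $d\sigma$ unless indicated otherwise.

\begin{Definition}
A {\it potential} is a real function $V$, of arbitrary sign, which belongs to $L^q(\Sp)$ for some $q>1$. Its {\it index} $\ind(V)$ is the number of negative eigenvalues of $\Delta-V$. Its {\it nullity} $\nul(V)$ is the dimension of the space $K_V=\ker(\Delta-V)$ of real {\it zero modes}.
\end{Definition}

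\begin{Theorem}\label{pot}
Every potential satisfies
\begin{equation}\label{potineq}
\int V\leqslant8\pi\ind(V).
\end{equation}
Equality holds if and only if $V=0$ or $Vg_0=2U^*g_0$ for a conformal diffeomorphism $U$ of $\Sp$.
\end{Theorem}

The proof of \eqref{potineq} goes as follows. We first arrange that $V$ has two independent zero modes, without raising the index or lowering the integral. Two zero modes determine a function $\omega\geqslant0$ with finitely many zeros. The potentials $V-2\Delta\log(\omega+\varepsilon)$ all have the same index and the same integral. As $\varepsilon\to0$, a bubble forms at each zero of $\omega$. It carries away mass $8\pi m$ and at least $2m-1$ negative eigenvalues, for some integer $m\geqslant1$. Since $2m-1\geqslant m$, it remains to apply the induction hypothesis to what is left.

\begin{Remark}
Apart from standard elliptic theory, we use only the uniformization theorem and, in the case of equality, the classical fact that harmonic maps $\Sp\to\Sp$ are holomorphic or antiholomorphic. No case of \eqref{isop} is assumed, not even $k=1$.
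\end{Remark}

\begin{Remark}
If $U\colon\Sp\to\mathbb S^n$ is a harmonic map of energy $\int|\nabla U|^2=8\pi d$ with an integer $d\geqslant2$, then Theorem~\ref{pot} gives $\ind(|\nabla U|^2)\geqslant d+1$. Thus Ejiri's bound \cite{Ejiri}, on which the proof in \cite{KNPP} rests, becomes a corollary.
\end{Remark}

\subsection*{Organization of the paper}
Section~\ref{history} reviews earlier work and identifies the ideas we borrow. In Section~\ref{nullity} we recall basic properties of the index and show how to create a second zero mode. Section~\ref{stream} deals with the Moutard transformation and the removal of bubbles. Both theorems are proved in Section~\ref{proofs}. The computation behind the Moutard transformation is carried out in Appendix~\ref{app}.

\section{Earlier results on eigenvalue bounds for the sphere}\label{history}

The case $k=1$ of Theorem~\ref{main} goes back to Hersch \cite{Hersch}. Korevaar \cite{Korevaar} obtained a bound linear in $k$, with a non-sharp constant. The sharp constant was found for $k=2$ by Nadirashvili \cite{Nad2002} and Petrides \cite{Pet2014}, and for $k=3$ by Nadirashvili and Sire \cite{NS3}. That $8\pi k$ cannot be lowered follows from the gluing construction of Colbois and El Soufi \cite{CE}.

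The proof for all $k$ in \cite{KNPP} relies on two substantial theories. The first is the existence and regularity of maximal metrics in the absence of bubbling, due to Nadirashvili and Sire \cite{NS} and Petrides \cite{Pet2018}; see also \cite{KNPP2}. The second is the theory of minimal spheres of Calabi and Barbosa, together with the index estimates of Ejiri \cite{Ejiri}, Montiel and Ros, and Nayatani; see the appendix of \cite{KNPP}. Karpukhin \cite{Kar} later gave a different approach to the index estimates, again by twistor methods, and also treated the projective plane. Among direct arguments, a recent inequality of Caniato \cite{Caniato}, proved with holomorphic test functions, implies $\bar\lambda_k\leqslant8\pi(2k-1)$.

Inequalities of the type \eqref{potineq} for potentials of arbitrary sign, with unspecified constants, were proved by Grigor'yan, Nadirashvili and Sire \cite{GNS}, by reduction to non-negative potentials. For us it is important to allow both signs, since our deformations need not preserve positivity.

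The work closest to ours in method is that of Chen, Long and Zhang \cite{CLZ} on multiplicities of eigenvalues. They apply on the sphere the double Moutard transformation studied by Taimanov and Tsarev \cite{TT}, and show that it preserves index and nullity. They also determine the behaviour of a stream function at its extrema, find $2m-1$ negative directions in each bubble, and descend to a potential of smaller index. Theorem~\ref{moutard}, Lemma~\ref{local} and the mechanism behind the index estimate in Proposition~\ref{remove} should therefore be credited to them. We prove all three in full.

What we add is the observation that this descent lowers $\int V$ by at most $8\pi$ per unit of index, the deformation in Proposition~\ref{second} which allows one to start the descent from an arbitrary potential, and the analysis of equality. The scheme is modelled on Schmincke's argument in dimension one \cite{Schmincke}, where eigenvalues are removed one at a time by Darboux transformations while the integral of the potential is monitored.

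\section{Schr\"odinger operators, index and nullity}\label{nullity}

The operator $\Delta-V$ is defined by the quadratic form
$$
Q_V(f)=\int\left(|\nabla f|^2-Vf^2\right),\qquad f\in H^1(\Sp).
$$
Denote its eigenvalues by $\mu_0(V)<\mu_1(V)\leqslant\dots$. The index is the largest dimension of a subspace on which $Q_V$ is negative definite. We use three standard facts.

\begin{itemize}
\item[(F1)] One has $|\int Vf^2|\leqslant C_q\|V\|_{L^q}\|f\|_{H^1}^2$, and each $\mu_j$ is continuous on $L^q$. Hence $\ind$ is lower semicontinuous, while $\nul$ and $\ind+\nul$ are upper semicontinuous. In particular, the index is constant along a continuous path of potentials of constant nullity.
\item[(F2)] Smooth functions vanishing near a given finite set are dense in $H^1(\Sp)$.
\item[(F3)] If $V$ is smooth, a nonzero $f\in K_V$ does not vanish to infinite order at any point \cite{Aronszajn}. By the equation, the first nonzero homogeneous term of its Taylor series in a local complex coordinate is a harmonic polynomial. We call it the {\it leading term} of $f$.
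\end{itemize}

The first deformation increases the potential near the nodal set of a zero mode until another zero mode appears.

\begin{Proposition}\label{second}
Let $V$ be smooth, with $\ind(V)=k\geqslant1$ and $\nul(V)=1$. Then there is a smooth potential $V'$ such that
$$
\ind(V')\leqslant k,\qquad\nul(V')\geqslant2,\qquad\int V'\geqslant\int V.
$$
\end{Proposition}

\begin{proof}
Let $u$ span $K_V$. For $t\geqslant0$ put
$$
u_t=\frac{u}{\sqrt{1+tu^2}},\qquad
V_t=\frac{V}{1+tu^2}+\frac{3t|\nabla u|^2}{(1+tu^2)^2}.
$$
The chain rule gives $\Delta u_t=V_tu_t$, so $\nul(V_t)\geqslant1$. Multiplying $\Delta u=Vu$ by $tu/(1+tu^2)$ and integrating by parts, we find
$$
\int V_t-\int V=\int\frac{t(2+tu^2)}{(1+tu^2)^2}\,|\nabla u|^2\geqslant0.
$$

As $k\geqslant1$, the function $u$ is orthogonal to the positive ground state, so it has a zero. By (F3), on every small circle around this zero $u$ changes sign and $\nabla u\ne0$. Choose $k+1$ zeros of $u$ at which $\nabla u\neq0$, and cut-off functions $\chi_0,\dots,\chi_k$ with disjoint supports, each equal to $1$ near one of them. Near each chosen zero, for large $t$, the set $\{|u|\leqslant t^{-1/2}\}$ has area at least $ct^{-1/2}$, and on it the second term of $V_t$ is at least $ct$. Since the first term is bounded, $Q_{V_t}(\chi_j)\to-\infty$. Thus $\ind(V_t)>k$ for large $t$.

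By (F1), the nullity cannot equal $1$ for all $t$, and there is a least $T>0$ with $\nul(V_T)\geqslant2$. The index equals $k$ on $[0,T)$, so $\ind(V_T)\leqslant k$. Take $V'=V_T$.
\end{proof}

\section{Stream functions and the Moutard transformation}\label{stream}

In this section $V$ is smooth. For $u,v\in K_V$ the form $*(v\,du-u\,dv)$ is closed, because $v\Delta u=u\Delta v$. Here $*dx=dy$ and $*dy=-dx$ in a complex coordinate $z=x+iy$. On the sphere this form is exact.

\begin{Definition}
A {\it stream function} of the pair $(u,v)$ is a real function $\omega$ such that $d\omega=*(v\,du-u\,dv)$. It is unique up to an additive constant, and is called {\it normalized} if $\min\omega=0$.
\end{Definition}

In a coordinate $z=re^{i\phi}$, the definition gives
\begin{equation}\label{coord}
\omega_z=i(uv_z-vu_z),\qquad r\omega_r=uv_\phi-vu_\phi,\qquad\omega_\phi=r(vu_r-uv_r).
\end{equation}

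\begin{Theorem}[\cite{TT,CLZ}]\label{moutard}
Let $\omega$ be a strictly positive stream function of two linearly independent zero modes of $V$. Then $V-2\Delta\log\omega$ has the same index and nullity as $V$.
\end{Theorem}

This is verified by a direct computation in Appendix~\ref{app}. We now let the minimum of $\omega$ go down to zero.

\begin{Lemma}[\cite{CLZ}]\label{local}
Let $\omega$ be the normalized stream function of linearly independent $u,v\in K_V$, and let $\omega(p)=0$. Then, in a complex coordinate centred at $p$,
\begin{equation}\label{expansion}
\omega=c|z|^{2m}+O(|z|^{2m+1})
\end{equation}
with $c>0$ and an integer $m\geqslant1$, called the order of $p$. If $m=1$, then $u(p)=v(p)=0$ and $du\wedge dv\neq0$ at $p$.
\end{Lemma}

\begin{proof}
Subtracting a multiple of $u$ from $v$ does not change $\omega$. So we may assume that the leading terms $A$ and $B$ of $u$ and $v$, of degrees $m$ and $n$, are linearly independent. Then $m+n\geqslant1$, and by \eqref{coord} we have $\omega=H+O(r^{m+n+1})$, where $H$ is homogeneous of degree $m+n$ and
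$$
(m+n)H=AB_\phi-BA_\phi,\qquad H_\phi=(m-n)AB.
$$
Suppose that $m\ne n$. The second identity shows that $H\not\equiv0$, and the first shows that $H$ has zero mean on circles around the origin. Thus $H$ changes sign, which contradicts $\omega\geqslant0$.

Hence $m=n$. Now $AB_\phi-BA_\phi$ is $r^{2m}$ times the Wronskian of two independent combinations of $\cos m\phi$ and $\sin m\phi$, which is a nonzero constant. Both assertions follow.
\end{proof}

In particular, $\omega$ has finitely many zeros.

\begin{Proposition}\label{remove}
Let $\omega$ be as in Lemma~\ref{local}, with zeros $p_1,\dots,p_M$ of orders $m_1,\dots,m_M$. Then the function $W=V-2\Delta\log\omega$, defined away from the zeros, is a potential, and
\begin{equation}\label{balance}
\int W=\int V-8\pi\sum_{j=1}^M m_j,\qquad
\ind(W)\leqslant\ind(V)-\sum_{j=1}^M(2m_j-1).
\end{equation}
\end{Proposition}

For example, if $V=2$ and $u,v$ are the coordinate functions $x_1,x_2$ in a suitable order, then $\omega=1-x_3$ and $W=0$.

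\begin{proof}
Near a zero of order $m$, scale $z$ so that $c=1$ in \eqref{expansion}. As $\omega$ is smooth, $\omega=|z|^{2m}(1+\eta)$ with $\nabla^l\eta=O(|z|^{1-l})$ for $l=0,1,2$. Since $\log|z|$ is harmonic, $W=O(1/|z|)$, so $W\in L^q$ for $q<2$. Moreover, $r\,\partial_r\log\omega\to2m$ as $r\to0$. Green's formula on the complement of small discs around the zeros gives $\int\Delta\log\omega=4\pi\sum m_j$, which is the first relation.

For $\varepsilon>0$ put $W_\varepsilon=V-2\Delta\log(\omega+\varepsilon)$. By Theorem~\ref{moutard}, $\ind(W_\varepsilon)=\ind(V)$. We exhibit $M+1$ negative subspaces for $Q_{W_\varepsilon}$.

By (F1) and (F2), $Q_W$ is negative definite on a space of dimension $\ind(W)$ consisting of smooth functions supported in a fixed compact set disjoint from the zeros. On this set $W_\varepsilon\to W$ uniformly, so $Q_{W_\varepsilon}$ is negative definite on the same space for small $\varepsilon$.

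Near a zero of order $m$, write $z=\varepsilon^{1/(2m)}e^{s+i\phi}$. On compact subsets of the cylinder with coordinates $(s,\phi)$ we have $\omega/\varepsilon\to e^{2ms}$ in $C^2$, whence
$$
W_\varepsilon\,d\sigma\to2\,\partial_s^2\log(1+e^{2ms})\,ds\,d\phi=2m^2\sech^2(ms)\,ds\,d\phi
$$
uniformly. The Dirichlet integral is conformally invariant, so on functions supported in such a subset $Q_{W_\varepsilon}$ converges to
$$
\iint\left(f_s^2+f_\phi^2-2m^2\sech^2(ms)f^2\right)ds\,d\phi.
$$
The function $h(s)=\sech(ms)$ satisfies $-h''-2m^2\sech^2(ms)h=-m^2h$. Hence on $f=h(s)P(\phi)$ the limit form equals
$$
\int_{\mathbb R}h^2\,ds\int_0^{2\pi}\left(P'^2-m^2P^2\right)d\phi.
$$
This is negative definite on the $(2m-1)$-dimensional space of trigonometric polynomials $P$ of degree less than $m$, and it remains so when $h$ is cut off sufficiently far away. For small $\varepsilon$ we obtain a negative subspace for $Q_{W_\varepsilon}$ of dimension $2m-1$, supported in an annulus which shrinks to the zero.

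For small $\varepsilon$ these $M+1$ subspaces have disjoint supports, and the second relation follows.
\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{pot}}\label{proofs}

\subsection{The inequality for potentials}
We prove by induction on $k$ that $\ind(V)\leqslant k$ implies $\int V\leqslant8\pi k$. For $k=0$ this is the inequality $Q_V(1)\geqslant0$.

Let $k\geqslant1$ and $\ind(V)\leqslant k$, that is, $\mu_k(V)\geqslant0$. Approximate $V$ in $L^q$ by smooth potentials $V_n$. The potentials $V_n+\mu_k(V_n)$ have $\mu_k=0$, and by (F1) their integrals tend to $\int V+4\pi\mu_k(V)\geqslant\int V$. So it suffices to treat a smooth $V$ with $\mu_k(V)=0$.

If $\nul(V)=1$, then $\ind(V)=k$, and we replace $V$ by the potential $V'$ of Proposition~\ref{second}. Thus we may assume that $\ind(V)\leqslant k$ and $\nul(V)\geqslant2$. Apply Proposition~\ref{remove} to two independent zero modes, and put $d=\sum m_j\geqslant1$. Then $\ind(W)\leqslant k-d$, and by the induction hypothesis
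$$
\int V=\int W+8\pi d\leqslant8\pi(k-d)+8\pi d=8\pi k.
$$
This proves \eqref{potineq}.

\subsection{The case of equality}
Call a potential {\it extremal} if it gives equality in \eqref{potineq}. The first lemma is the familiar separation argument from the theory of extremal metrics; compare \cite{Nad1996,FS}.

\begin{Lemma}\label{map}
An extremal potential $V$ is smooth. Moreover, $V=|\nabla U|^2$ for a map $U=(U_1,\dots,U_N)$ with $N=\nul(V)$, $U_i\in K_V$ and $|U|=1$.
\end{Lemma}

\begin{proof}
Let $V\in L^q$. By elliptic regularity, $K_V\subset W^{2,q}\subset C^0$. Finite sums of squares of zero modes form a closed convex cone in a finite-dimensional subspace of $L^2$. By diagonalization, each element of the cone is a sum of $N$ squares.

Suppose that $1$ is not in the cone. Then some $h\in L^2$ satisfies $\int h>0$ and $\int hf^2\leqslant0$ for all $f\in K_V$. Subtracting a small constant and approximating, we may assume that $h$ is smooth, $\int h>0$, and $\int hf^2\leqslant-\kappa\|f\|^2$ on $K_V$, where $\kappa>0$ and the norm is that of $L^2$. Let $\mu$ be the least positive eigenvalue of $\Delta-V$. For $f\in K_V$ and $e$ in the positive spectral subspace,
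$$
Q_{V+th}(f+e)\geqslant(\mu-Ct)\|e\|^2-2Ct\|e\|\,\|f\|+\kappa t\|f\|^2\geqslant0
$$
if $t>0$ is small. So $V+th$ has index at most $\ind(V)$ and a larger integral than $V$, contrary to \eqref{potineq}.

Thus $|U|^2=1$ for some $U$ with components in $K_V$. Applying $\Delta$ gives $V=|\nabla U|^2$. If $q<2$, the Sobolev embedding now yields $V\in L^{q/(2-q)}$, which doubles the quantity $1-1/q$. After finitely many steps we reach $q\geqslant2$, and then $V$ lies in every $L^q$ with $q<\infty$. Hence $U\in C^{1,\alpha}$, and Schauder estimates for $\Delta U=|\nabla U|^2U$ show that $U$ and $V$ are smooth.
\end{proof}

\begin{Lemma}\label{jet}
Let $V$ be extremal, and let $p$ be a zero of the normalized stream function $\omega$ of linearly independent $u,v\in K_V$. Then at $p$
\begin{equation}\label{conditions}
u=v=0,\qquad du\wedge dv\neq0,\qquad u_zv_{zz}=v_zu_{zz}.
\end{equation}
\end{Lemma}

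\begin{proof}
By \eqref{balance},
$$
0=8\pi\ind(V)-\int V\geqslant\Bigl(8\pi\ind(W)-\int W\Bigr)+8\pi\sum_j(m_j-1).
$$
Both terms on the right are non-negative, so they vanish. Hence all $m_j=1$, and Lemma~\ref{local} gives the first two assertions. Also, $W$ is extremal, so it is bounded by Lemma~\ref{map}.

A real cubic form is $|z|^2$ times a linear function plus a harmonic polynomial. Therefore near $p$
$$
\omega=c|z|^2(1+\eta),\qquad\eta=\ell+r\re(\gamma e^{3i\phi})+E,
$$
where $\ell$ is linear, $\gamma\in\mathbb C$, and $\nabla^lE=O(r^{2-l})$ for $l=0,1,2$. It follows that
$$
(\partial_x^2+\partial_y^2)\log\omega=-8r^{-1}\re(\gamma e^{3i\phi})+O(1).
$$
As $W$ is bounded, $\gamma=0$, that is, $\omega_{zzz}(p)=0$. Differentiating the first identity in \eqref{coord} twice gives $\omega_{zzz}=i(u_zv_{zz}-v_zu_{zz})$ at $p$.
\end{proof}

\begin{Lemma}\label{three}
An extremal potential has nullity at most $3$.
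\end{Lemma}

\begin{proof}
We may assume that $\nul(V)\geqslant2$. Among independent pairs in $K_V$, choose a pair $(u_0,v_0)$ whose normalized stream function has the fewest zeros, say $p_1,\dots,p_M$. Take small disjoint discs $D_j$ centred at $p_j$. Let $(u,v)$ be close to $(u_0,v_0)$. The zeros of its normalized stream function lie in $\bigcup D_j$, and they are common zeros of $u$ and $v$. Since $du_0\wedge dv_0\neq0$ at $p_j$, each $D_j$ contains at most one common zero. By the minimality of $M$, each $D_j$ contains a zero of the stream function. Consequently,
\begin{itemize}
\item[$(*)$] for all pairs $(u,v)$ near $(u_0,v_0)$, the relations \eqref{conditions} hold at any common zero of $u$ and $v$ in $D_1$.
\end{itemize}

By Lemma~\ref{map} there is $w\in K_V$ with $w(p_1)\neq0$. The functions $X=u_0/w$ and $Y=v_0/w$ are local coordinates centred at $p_1$. Fix $p$ near $p_1$, and put $u=u_0-X(p)w$ and $v=v_0-Y(p)w$. Suppose that $f\in K_V$ vanishes at $p$ together with its differential. Applying $(*)$ to $(u,v)$ and to $(u,v+\tau f)$ with small $\tau\ne0$, we get $u_zf_{zz}=0$ at $p$, so $f_{zz}(p)=0$. The equation $\Delta f=Vf$ gives $f_{z\bar z}(p)=0$. Thus the whole Hessian of $f$ vanishes at $p$.

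Now let $f\in K_V$ be arbitrary. Subtracting a linear combination of $w,u_0,v_0$ from $f$ amounts to subtracting an affine function of $X,Y$ from $f/w$. In this way we can make $f$ and $df$ vanish at $p$. Hence the Hessian of $f/w$ in the coordinates $X,Y$ vanishes at every $p$ near $p_1$. So $f$ is a linear combination of $w,u_0,v_0$ near $p_1$, and therefore everywhere by (F3).
\end{proof}

Let $V\neq0$ be extremal. By Lemmas~\ref{map} and~\ref{three}, after adding zero components if necessary, $V=|\nabla U|^2$ for a non-constant map $U\colon\Sp\to\Sp$ with $\Delta U=|\nabla U|^2U$. Such a map is harmonic, hence holomorphic or antiholomorphic \cite{EW}. In particular, it is onto, and $U\times dU=\pm*dU$. The third component of this identity reads
$$
U_1\,dU_2-U_2\,dU_1=\pm*dU_3.
$$
So $1-U_3$ is the normalized stream function of one of the independent pairs $(U_1,U_2)$ and $(U_2,U_1)$. Given any point $p$, rotate the target so that $U_3(p)=1$. Lemma~\ref{jet} then gives $dU_1\wedge dU_2\neq0$ at $p$. Thus $U$ is an unbranched covering of the sphere, hence a conformal diffeomorphism, and $Vg_0=2U^*g_0$.

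Conversely, $V=0$ is extremal, and by conformal invariance a potential with $Vg_0=2U^*g_0$ has the same index $1$ and the same integral $8\pi$ as the constant $2$. Theorem~\ref{pot} is proved. \qed

\subsection{From potentials to metrics}
Let $g$ be as in Theorem~\ref{main}. By uniformization we may assume that $g=\rho g_0$. Since $\beta>-1$ at every conical point, $\rho\in L^q$ for some $q>1$. The eigenvalues of $g$ are the min-max values of $\int|\nabla f|^2/\int\rho f^2$ on $H^1(\Sp)$. Hence the index of $V=\lambda_k(\Sp,g)\rho$ is the number of eigenvalues of $g$ less than $\lambda_k(\Sp,g)$, which is at most $k$. By Theorem~\ref{pot},
$$
\bar\lambda_k(\Sp,g)=\int V\leqslant8\pi\ind(V)\leqslant8\pi k.
$$
If $\bar\lambda_k(\Sp,g)=8\pi k$, then $V$ is extremal and nonzero. So $\lambda_k(\Sp,g)\,g=2U^*g_0$ and $\int V=8\pi$, which means that $g$ is round and $k=1$. Conversely, a round metric has $\bar\lambda_1=8\pi$.

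\subsection{Sharpness}
We give an explicit version of the gluing construction of \cite{CE}. Regard $\Sp$ as a cylinder with two poles added, so that $g_0=\sech^2s\,(ds^2+d\phi^2)$. Put
$$
g_T=\sum_{j=1}^kg_{T,j},\qquad g_{T,j}=\sech^2(s-jT)\,(ds^2+d\phi^2).
$$
Each $g_{T,j}$ is a round metric of area $4\pi$, so $g_T$ is smooth and has area $4\pi k$. As $T\to\infty$, the metric $g_T$ becomes round on each strip $|s-jT|\leqslant R$, while the components of the complement of these strips have diameter $O(e^{-R})$. Thus $g_T$ degenerates to a chain of $k$ touching unit spheres.

In view of \eqref{isop}, it remains to exclude that $\lambda_k(\Sp,g_T)\leqslant\lambda<2$ along a sequence $T\to\infty$. Suppose that this happens. In the span of the first $k+1$ eigenfunctions choose $f$ with $\int|\nabla f|^2=1$ and with zero mean for each of the $k$ metrics $g_{T,j}$. The translates $f_j(s,\phi)=f(s+jT,\phi)$ have zero mean and unit energy on $(\Sp,g_0)$, and $\lambda\sum_j\int f_j^2\geqslant1$. Along a subsequence, $f_j\to F_j$ weakly in $H^1$ and strongly in $L^2$. For each $R$ the strips are eventually disjoint, so $\sum_j\int|\nabla F_j|^2\leqslant1$. Since each $F_j$ has zero mean and $\lambda_1(\Sp,g_0)=2$,
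$$
1\leqslant\lambda\sum_j\int F_j^2\leqslant\frac\lambda2\sum_j\int|\nabla F_j|^2<1,
$$
a contradiction. Hence $\bar\lambda_k(\Sp,g_T)\to8\pi k$, and Theorem~\ref{main} is proved. \qed

\appendix
\section{Theorem~\ref{moutard}: the computation}\label{app}

Let $\omega>0$ be a stream function of independent $u,v\in K_V$, and put $\widetilde V=V-2\Delta\log\omega$.

\subsubsection*{I. Transformation of zero modes}
Define a bracket by $df\wedge dh=\{f,h\}\,d\sigma$. The definition of $\omega$ gives, for every function $h$,
\begin{equation}\label{bracket}
\nabla\omega\cdot\nabla h=u\{h,v\}+v\{u,h\},\qquad\Delta\omega=-2\{u,v\}.
\end{equation}
Given $f\in K_V$, let $a$ and $b$ be any stream functions of $(v,f)$ and $(f,u)$, respectively. Put
$$
\theta=\omega f+au+bv,\qquad D=f\{u,v\}+u\{v,f\}+v\{f,u\}.
$$
The cyclic sum $f\,d\omega+u\,da+v\,db$ vanishes identically, so
\begin{equation}\label{dtheta}
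d\theta=\omega\,df+a\,du+b\,dv.
\end{equation}
By \eqref{bracket}, $\nabla\omega\cdot\nabla f=f\{u,v\}-D$. Permuting cyclically, we have $\nabla a\cdot\nabla u=u\{v,f\}-D$ and $\nabla b\cdot\nabla v=v\{f,u\}-D$. These three expressions add up to $-2D$. Also, $\nabla\omega\cdot\nabla u=u\{u,v\}$ and $\nabla\omega\cdot\nabla v=v\{u,v\}$. Therefore \eqref{dtheta} yields
$$
(\Delta-V)\theta=2D,\qquad\nabla\omega\cdot\nabla\theta=\theta\{u,v\}-\omega D.
$$
By the quotient rule and \eqref{bracket},
$$
\omega^2(\Delta-\widetilde V)\frac\theta\omega=\omega(\Delta-V)\theta+2\nabla\omega\cdot\nabla\theta+\theta\Delta\omega=0.
$$
Thus $\theta/\omega\in K_{\widetilde V}$.

\subsubsection*{II. Nullity}
Let $f$ range over a complement of $\operatorname{span}(u,v)$ in $K_V$. Since $a$ and $b$ each contain a free constant, the triples $(f,a,b)$ form a vector space of dimension $\nul(V)$. We claim that the linear map $(f,a,b)\mapsto\theta/\omega$ is injective.

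Suppose that $\theta\equiv0$, and put $\alpha=-a/\omega$ and $\beta=-b/\omega$. Then $f=\alpha u+\beta v$, and $df=\alpha\,du+\beta\,dv$ by \eqref{dtheta}. Hence
$$
da=*(f\,dv-v\,df)=-\alpha\,d\omega,\qquad db=*(u\,df-f\,du)=-\beta\,d\omega.
$$
Comparing with $a=-\alpha\omega$ and $b=-\beta\omega$, we see that $\alpha$ and $\beta$ are constant. So $f\in\operatorname{span}(u,v)$, which forces $f=0$ and then $a=b=0$. Therefore $\nul(\widetilde V)\geqslant\nul(V)$.

Taking $f=0$ and constant $a,b$ shows that $v/\omega$ and $u/\omega$ belong to $K_{\widetilde V}$. The pair $(v/\omega,u/\omega)$ has the positive stream function $1/\omega$, and $\widetilde V-2\Delta\log(1/\omega)=V$. The same argument thus gives the opposite inequality.

\subsubsection*{III. Index}
For $0<t\leqslant1$ the function $\omega+(1-t)/t$ is also a positive stream function of $(u,v)$. Hence the continuous path
$$
V-2\Delta\log(1-t+t\omega),\qquad0\leqslant t\leqslant1,
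$$
from $V$ to $\widetilde V$ has constant nullity. By (F1), it has constant index. \qed

\end{document}
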